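\documentclass[11pt,reqno]{amsproc}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bullpar}[1]{\vspace{.5em}\noindent $\bullet$ {\bfseries #1.}}

\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ri}{\mathrm{Ri}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\sC}{\mathsf C}
\newcommand{\fb}{\mathfrak b}

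\begin{document}

\title{Generic nonlinear instability of stably stratified shear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q31, 76B70, 76E30, 35B53}
\keywords{Boussinesq equations, nonlinear instability, inviscid damping, Liouville theorem}

\begin{abstract}
We study the nonlinear dynamics of the inviscid Boussinesq equations near stably stratified monotone shear flows. For every such flow in the periodic strip, we prove that an explicit open and dense set of initial data leaves a fixed Lipschitz neighbourhood of the equilibrium in finite time, and that shear flows are the only solutions that stay in this neighbourhood for all positive and negative times. There is no spectral hypothesis and no restriction on the Richardson number. Under the Miles--Howard condition, gradients grow at almost the linear rate $t^{1/2}$ until the solution exits. The same results hold in the periodic channel if no internal wave outruns the flow. Without any global hypothesis, a single level with nonzero shear and stable stratification makes a flow nonlinearly unstable. The main tool is a monotonicity formula for time averages along particle trajectories, which gives nonlinear inviscid damping for solutions with only one bounded derivative.
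\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the eventual fate of a small disturbance of a stably stratified shear flow in an ideal fluid. Linear theory says that the disturbances of velocity and density are damped, at rates set by the local Richardson number, while their gradients grow. We show that the growth survives in the full nonlinear equations, for general profiles and generic data. A generic perturbation, however small and however smooth, is driven out of a fixed Lipschitz neighbourhood of the equilibrium. Moreover, this neighbourhood contains no complete orbit other than the shear flows.

\subsection{The Boussinesq equations}

Let $\T=\R/2\pi\mathbb Z$. The fluid fills $\T\times I$, where $I=\R$ (the \emph{strip}) or $I=[0,1]$ (the \emph{channel}). In terms of the velocity $\bv=(u,v)$, the pressure $\Pi$ and the buoyancy $b=-\mathfrak g\rho$, where $\rho$ is the density and $\mathfrak g$ is gravity, the equations are
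\begin{equation}\label{eq:B}
\p_t\bv+\bv\cdot\nabla\bv+\nabla\Pi=b\,e_2,\qquad \p_tb+\bv\cdot\nabla b=0,\qquad \nabla\cdot\bv=0 .
\end{equation}
By a \emph{solution} we mean a $C^1$ triple $(\bv,b,\Pi)$ satisfying \eqref{eq:B} and $\int_\T v\dd x=0$, with $v=0$ on the walls of the channel. Every pair
\[
\bar\bv=(U(y),0),\qquad b=B(y)
\]
is an equilibrium, which we call a shear flow. We take $U$ and $B$ smooth, with bounded derivatives of every positive order. Where $U'\ne0$, we set
\[
\Ri(y):=\frac{B'(y)}{U'(y)^2},\qquad \mu(y):=\operatorname{Re}\sqrt{\tfrac14-\Ri(y)} .
\]

Miles \cite{Miles} and Howard \cite{Howard} showed that there are no growing modes if the Richardson number $\Ri$ is at least $\frac14$ everywhere. For the Couette flow with $\Ri>\frac14$, Hartman \cite{Hartman} found that linear disturbances of the velocity decay like $t^{-1/2}$ while the vorticity grows like $t^{1/2}$. Rigorous linear results were obtained in \cite{YL,BCZD,CZN}. Enciso and Nualart \cite{EN} treated a class of monotone flows in a channel, with local rates $t^{-1/2+\mu(y)}$ for the decay and $t^{1/2+\mu(y)}$ for the growth.

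At the nonlinear level, Bedrossian, Bianchini, Coti Zelati and Dolce \cite{BBCZD} proved that Gevrey perturbations of size $\ep$ of the Couette flow with $\Ri>\frac14$ obey the linear rates up to times of order $\ep^{-2}$. It is asked in \cite{EN} what remains true for other profiles, and whether the solution is ultimately forced out of the perturbative regime. We answer the second question, with the perturbative regime measured in the Lipschitz norm.

\subsection{Main results}

We use two hypotheses on the equilibrium.
\begin{itemize}
\item[H0] The flow is monotone and stably stratified: $\inf_IU'>0$ and $\inf_IB'>0$.
\item[H1] (Channel only.) There holds $\Lambda_*:=\max\{\Lambda(U(0)),\Lambda(U(1))\}<1$, where
\[
\Lambda(c):=\sup_{0\neq\zeta\in H^1_0(0,1)}\frac{\int_0^1B'|\zeta|^2\dd y}{\int_0^1(U-c)^2(|\zeta'|^2+|\zeta|^2)\dd y}.
\]
\end{itemize}
Under H0 we have $\mu_*:=\sup_I\mu<\frac12$. Hypothesis H1 says that no internal wave travels faster or slower than all of the fluid. It forces $\Ri<\frac14$ at the walls but puts no bound on $\Ri$ in the interior. For instance, it holds if $U=y$, $B'=\frac18$ outside a thin interior layer, and the integral of $B'$ over that layer is small. Whenever H1 is assumed, we consider solutions with $b=B$ on the walls, a property that the evolution preserves.

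We measure the distance to the equilibrium by
\[
d_\infty(t):=\|\nabla(\bv-\bar\bv)\|_{L^\infty}+\|b-B\|_{W^{1,\infty}},\qquad
d_2(t):=\|\nabla(\bv-\bar\bv)\|_{L^2}+\|b-B\|_{H^1}.
\]
When $d_\infty$ is small, the level sets of $r:=B^{-1}(b)$, called \emph{isopycnals}, are graphs over $\T$. Let $\xi(x,y)$ be the height of the point $(x,y)$ above the mean height of the isopycnal through it. The \emph{pseudomomentum} of a datum with $d_2<\infty$ is
\begin{equation}\label{eq:P}
P:=\int_{\T\times I}\big(\p_y(u-U(r))-\p_xv\big)\,\xi\dd x\dd y .
\end{equation}
If the datum has vorticity perturbation $\ep\omega$ and buoyancy $B-\ep B'\theta$, with $\omega,\theta$ smooth, compactly supported and of zero mean in $x$, then $P=\ep^2\int(\frac12U''\theta^2-\omega\theta)+O(\ep^3)$.

\begin{bigtheorem}\label{thm:A}
Assume H0, and H1 in the channel. Let $\frac{\mu_*}2<\kappa<\frac14$. There are $\delta_0,c>0$ such that every solution with $d_\infty(0)<\delta_0$ and $d_2(0)<\infty$ has the following properties.
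\begin{itemize}
\item \emph{Exit:} if $P\neq0$, then $d_\infty(t)\le\delta_0$ cannot hold for all $t\ge0$.
\item \emph{Growth:} if $d_\infty\le\delta_0$ on $[0,T]$ with $T\ge1$, then
\begin{equation}\label{eq:growth}
\sup_{0\le t\le T}d_2(t)\ge c\,|P|^{\frac12}\,T^{\frac12-\kappa}.
\end{equation}
\end{itemize}
Among these initial data, the condition $P\ne0$ is open in $W^{1,\infty}\cap H^1$, and it can be achieved by an arbitrarily small $C^\infty_c$ modification of any datum.
\end{bigtheorem}

Perturbations in $H^s$, $s\ge3$, give rise to a unique local solution, which persists while $d_\infty$ stays bounded (the standard energy argument, as in \cite{CN}). For such data the solution therefore really reaches the distance $\delta_0$.

If $\Ri\geq\frac14$ in the strip, then $\kappa$ can be arbitrarily small. For data with $|P|\approx\ep^2$, \eqref{eq:growth} is then Hartman's rate $\ep\,T^{1/2}$ up to the factor $T^{-\kappa}$, and $d_\infty+d_2$ reaches $\delta_0$ within a time $O(\ep^{-2/(1-2\kappa)})$. By \cite{BBCZD}, the exponents $\frac12$ and $2$ cannot be improved.

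Our second result has no exceptional set and requires no decay at infinity.

\begin{bigtheorem}\label{thm:B}
Assume H0, and H1 in the channel. There is $\delta_0>0$ such that every solution with $d_\infty(t)\le\delta_0$ for all $t\in\R$ is a stationary shear flow.
\end{bigtheorem}

Thus \emph{every} datum that is not a shear flow exits in at least one time direction. In particular, apart from shear flows, the neighbourhood contains no steady states, travelling waves, or periodic or quasi-periodic motions. Since \eqref{eq:B} is invariant under $(t,x,v)\mapsto(-t,-x,-v)$, every smooth non-shear datum with $u,b$ even and $v$ odd in $x$ exits forward in time.

Our third result drops H0 and H1. It covers non-monotone flows, channel flows with $\Ri>\frac14$ up to the walls, and smooth equilibria with compactly supported stratification as in \cite{EN}.

\begin{bigtheorem}\label{thm:C}
Consider any shear flow in the strip or the channel. Suppose that $U'(y_*)\ne0$ and $B'(y_*)>0$ at an interior point $y_*$, and let $\gamma>2/(1-2\mu(y_*))$. There are an interval $I'$ around $y_*$ and $\delta_0>0$ with the following property. For every $s\in\mathbb N$ and all small enough $\epsilon>0$, there is a perturbation in $C^\infty_c(\T\times I')$, of $C^s$ norm at most $\epsilon$, whose smooth solution cannot exist on $[0,\epsilon^{-\gamma}]$ and satisfy there
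\[
\|\nabla(\bv-\bar\bv)\|_{L^\infty(\T\times I')}+\|b-B\|_{W^{1,\infty}(\T\times I')}\le\delta_0 .
\]
\end{bigtheorem}

\begin{remark}
These theorems say nothing about the solution after it exits. We do not prove overturning or blow-up, and the velocity may well continue to be damped. We also leave open whether a non-shear solution with $P=0$ can stay for all $t\ge0$ near a flow with $\Ri>\frac14$.
\end{remark}

\subsection{Refinements and further estimates}

Behind Theorems \ref{thm:A} and \ref{thm:B} is a nonlinear inviscid damping estimate that needs a single derivative.

\begin{bigtheorem}\label{thm:D}
Assume H0, and H1 in the channel. Let $2\mu_*<\alpha<1$. There are $\delta_0,C>0$ such that, if $T\geq1$ and $d_\infty\le\delta_0$ on $[0,T]$, then
\[
\int_{T/3}^{2T/3}\big(\|\p_x\bv\|_{L^2}^2+\|\p_xb\|_{L^2}^2\big)\dd t\le C\,T^{\alpha-1}\sup_{0\le t\le T}d_2(t)^2 .
\]
\end{bigtheorem}

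Apart from the borderline case $\Lambda_*=1$, hypothesis H1 is necessary for Theorems \ref{thm:B} and \ref{thm:D}.

\begin{bigtheorem}\label{thm:E}
In the channel, assume H0 and $\Lambda_*>1$. Then there are non-shear travelling waves, with $b=B$ on the walls, for which $d_\infty$ is arbitrarily small.
\end{bigtheorem}

\subsection{A heuristic explanation}

In the linear theory with $\Ri>\frac14$, the displacement $\xi$ has size $\ep t^{-1/2}$ and the vorticity has size $\ep t^{1/2}$. Their product is constant because it is essentially $P$, and $P$ is conserved by the nonlinear equations too. So if $P\ne0$ and the isopycnals flatten, the vorticity and the density gradient cannot both stay bounded.

What has to be proved is that the isopycnals of a solution that stays Lipschitz-close do flatten. In a homogeneous fluid there is no damping at this regularity, because of the steady cat's-eye flows of Lin and Zeng \cite{LZ}. Stratification removes this obstruction: a cat's eye would roll up the isopycnals, and these must remain graphs.

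\subsection{Literature review}

Nonlinear inviscid damping for the Euler equations in periodic geometries is known for Gevrey perturbations \cite{BM,IJ,MZ}, and \cite{BBCZD} follows that approach. Guo and Luo \cite{GL} obtained damping at low regularity for signed vorticity in horizontally unbounded domains, by monotone functionals that detect its escape to infinity. That mechanism is not available when $x\in\T$.

The closest results to Theorems \ref{thm:A} and \ref{thm:C} are \cite{BBCZD} and the explicit growing plane waves discussed by Zillinger \cite{Zil}, both for the Couette flow with constant stratification. Spectrally unstable stratified flows are treated by Lin, Wang and Zeng \cite{LWZ}. Conserved and monotone quantities have been used to force gradient growth by Kiselev, Park and Yao \cite{KPY}, for Boussinesq data with symmetry and sign conditions, and twisting has been used to the same end by Drivas, Elgindi and Jeong \cite{DEJ}.

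The closest result to Theorem \ref{thm:B} is due to Nualart, Park and Pe\~nafiel-Tom\'as \cite{NPP}. They show that smooth \emph{steady} solutions that are $C^2$-close to a shear flow with nonresonant simple stagnation levels are shear flows, by unique continuation from the stagnation line. The quadratic form in H1 appears in their work on flows without stagnation. Our argument also propagates information outwards from the critical layer, but for time-dependent solutions.

Several ingredients are classical. The pseudomomentum comes from wave--mean flow theory \cite{AM,SS}, and the absorption of waves at critical layers goes back to Booker and Bretherton \cite{BB}. The variables in \eqref{eq:VWF} are a physical-space version of the symmetrisations in \cite{Howard,BCZD}. Theorem \ref{thm:E} is a routine bifurcation for Long's equation \cite{Long}. To our knowledge, the monotonicity formula of Section \ref{sec:mono} is new.

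\subsection{Organization of the paper}

Section \ref{sec:ideas} outlines the argument. Section \ref{sec:calc} collects exact identities along isopycnals. Section \ref{sec:mono} proves the monotonicity formula, which Section \ref{sec:local} turns into a local damping estimate. Section \ref{sec:channel} deals with the walls, and Section \ref{sec:proofs} proves the theorems.

\section{Main ideas and sketch of the proof}\label{sec:ideas}

\subsection{Damping along trajectories}
We attach to each particle a vector $Z$ that records its vorticity and the thickness and slope of its isopycnal layer. The size of $Z$ is controlled by $d_\infty$, and its material derivative $\dot Z$ is comparable to $\p_x(\bv,b)$. Damping thus means that $Z$ varies slowly along trajectories.

\subsection{The monotonicity formula}
A Poisson bracket of two functions of the particle label has integral zero, even if the functions are built from the solution at different times. We apply this to averages of the solution over a time $\lambda$ along trajectories. Let $E(\lambda)$ be the squared space-time $L^2$ norm of the averaged horizontal derivatives. Since neighbouring isopycnals slide past each other, the bracket identity becomes a differential inequality in $\lambda$:
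\[
-\lambda E'(\lambda)\le 2mE(\lambda)+\text{errors},\qquad \mu_*<m<\tfrac12 .
\]
So $E$ cannot decay faster than $\lambda^{-2m}$ unless it is as small as the errors. But $E$ does decay faster, because it is built from averages of the time derivative of a bounded quantity. The nonlinear errors involve only increments of $Z$ in time, so no spatial derivative is lost.

\subsection{Closing the estimate}
This controls the low time frequencies of $\dot Z$, and a virial identity controls the high ones. In the channel, finitely many horizontal wavenumbers remain. We treat them with the Taylor--Goldstein equation, using H1 for phase speeds near or beyond the wall velocities, and integrating outwards from the critical layer for the others.

\section{Isopycnal calculus}\label{sec:calc}

\subsection{Setting}
Sections \ref{sec:calc}--\ref{sec:local} apply in two settings. In the \emph{global} one, H0 holds, $I'=I''=I$, and $b=B$ on the walls if there are any. In the \emph{local} one, $I'$ is a compact interval on which $U',B'>0$, and $I''$ is a compact interval in its interior. We fix $m$ and $\alpha$ with
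\[
\sup_{I'}\mu<m<\tfrac\alpha2<\tfrac12 .
\]
We consider a solution on $[0,T]$, $T\ge1$, that is $2\pi/K$-periodic in $x$ for an integer $K\ge1$ and satisfies $d_\infty\le\delta$, with the norms taken over $\T\times I'$. Implicit constants depend only on $U,B,I',I'',m,\alpha$, and $\delta$ is small in terms of these.

For $r\in I''$, the isopycnal $\{b=B(r)\}$ in $\T\times I'$ is a graph $y=Y(t,x,r)$ with $|Y-r|\lesssim\delta$. It is a material curve, since $b$ is transported. Spatial integrals are taken over the union of these curves. A \emph{weight} is a compactly supported Lipschitz function of $r\in I''$. It is \emph{interior} if it vanishes at the endpoints of $I''$, if there are any. The only other weight that we use is the constant $1$ in the channel.

\subsection{Kinematics}
Subscripts $x,y$ on $u,v,r$ denote Eulerian derivatives, and a dot is the material derivative. Let $\{f,g\}=f_xg_y-f_yg_x$ and
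\[
\p_af:=\{f,r\},\qquad \sigma:=U'(r),\qquad n:=B'(r).
\]
The vector field $\p_a$ is tangent to the isopycnals. It is carried by the flow, since the flow preserves area and $r$. We put
\[
J:=\p_ax=r_y,\qquad q:=\p_ay=-r_x,\qquad p:=\p_au,\qquad \Omega:=u_y-v_x .
\]
Then
\begin{equation}\label{eq:kin}
\dot J=p=Ju_x+qu_y,\qquad \dot q=\p_av=Jv_x-qu_x,\qquad \dot\Omega=-b_x=nq .
\end{equation}
For $C^1$ solutions, the last identity follows by applying Kelvin's formula $\frac{\mathrm d}{\mathrm dt}\oint\bv\cdot\mathrm d\ell=\oint b\dd y$ to small material loops. The vector
\[
Z:=(J-1,\ \Omega-\sigma,\ q)
\]
satisfies $|Z|+|\dot Z|\lesssim\delta$ and $\|Z\|_{L^2}\lesssim d_2$. By \eqref{eq:kin},
\begin{equation}\label{eq:approx}
u_x=p-\sigma q+O(\delta|\dot Z|),\qquad v_x=\dot q+O(\delta|\dot Z|),\qquad |\dot Z|\approx|\p_x\bv|+|\p_xb| .
\end{equation}

On each isopycnal, the measure $\mathrm da:=J^{-1}\mathrm dx$ is preserved by the flow, and $\mathrm dx\dd y=\mathrm da\dd r$. We have $\oint\p_af\dd a=0$. Let $\psi$ be a weight and $f,g\in C^1$. If $\psi$ is interior, or if $f$ vanishes on the walls, then $\int\{f,\psi g\}=0$, that is,
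\begin{equation}\label{eq:bracket}
\int\psi\,\{f,g\}=-\int\psi'\,g\,\p_af .
\end{equation}

Let $\langle f\rangle$ be the average of $f$ with respect to $x$ along an isopycnal, and let $f^\sharp:=f-\langle f\rangle$. Thus $\xi=y^\sharp$. The flux across an isopycnal equals the flux across a horizontal circle, so
\begin{equation}\label{eq:flux}
\oint(Jv-qu)\dd a=\oint(v\dd x-u\dd y)=0 .
\end{equation}
Hence $\langle y\rangle$ does not depend on time, $\dot\xi=v$, and $\langle v\rangle=\langle u^\sharp\p_xY\rangle$. The Poincar\'e inequality on each isopycnal now gives
\begin{equation}\label{eq:poinc}
\oint\xi^2\dd a\lesssim K^{-2}\oint q^2\dd a,\qquad
\oint\big(|u^\sharp|^2+v^2\big)\dd a\lesssim K^{-2}\oint|\dot Z|^2\dd a .
\end{equation}

\subsection{The pseudomomentum}
For a weight $\psi$, let $P_\psi(t):=\int\psi\,(\Omega-\sigma J)\,\xi$. With $\psi=1$ this is \eqref{eq:P}.

\begin{lemma}\label{lem:P}
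There holds
\[
|P_\psi|\lesssim K^{-1}\Big(\int|\psi||Z|^2\Big)^{\frac12}\Big(\int|\psi|q^2\Big)^{\frac12},\qquad
\Big|\frac{\mathrm dP_\psi}{\mathrm dt}\Big|\lesssim K^{-2}\int|\psi'||\dot Z|^2 .
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:poinc}. Since $\oint J\xi\dd a=\oint\xi\dd x=0$, we have $P_\psi=\int\psi\,\Omega\,\xi$. By \eqref{eq:kin}, and because $\Omega v=\p_y(uv)+\frac12\p_x(u^2-v^2)$,
\[
\frac{\mathrm dP_\psi}{\mathrm dt}=\int\psi\,(n\,\xi\,\p_a\xi+\Omega v)=\int\psi\,\Omega v=-\int\psi'\Big(Juv-\frac q2(u^2-v^2)\Big).
\]
Replacing $u$ by $u^\sharp$ changes the last parenthesis by $\langle u\rangle(Jv-qu)+\frac12\langle u\rangle^2q$, which has integral zero on each isopycnal by \eqref{eq:flux}. We conclude by \eqref{eq:poinc}.
\end{proof}

\subsection{Lagrangian labels}
From now on we compose all functions with the flow map and regard them as functions of $t$ and of the initial position $z=(z_1,z_2)$. The dot becomes $\p_t$, and $r$, $\sigma$, $n$, $\p_a$ do not depend on time. Neither does the transversal vector field $\p_r:=J(0)^{-1}\p_{z_2}$. Brackets may be computed in $z$, where
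\[
\{f,g\}=\p_af\,\p_rg-\p_rf\,\p_ag,
\]
and \eqref{eq:bracket} holds for arbitrary $C^1$ functions of $z$.

At any time, both $\p_r$ and the Eulerian field $J^{-1}\p_y$ map $r$ to $1$, so they differ by a multiple of $\p_a$. Let $X(t,z)$ be the horizontal position of the particle, and let $\Sigma:=\p_rX/J$. Then
\begin{equation}\label{eq:twist}
\p_rf=\Sigma\,\p_af+J^{-1}f_y,\qquad \dot\Sigma=\frac{\p_ru-\Sigma p}{J}=\frac{u_y}{J^2}=\sigma+O(\delta).
\end{equation}
We extend $\Sigma$ continuously to $t\in\R$ by setting $\dot\Sigma=\sigma$ outside $[0,T]$.

\section{The monotonicity formula}\label{sec:mono}

\subsection{Cut-offs and norms}
A \emph{cut-off} is a Lipschitz function $\chi:[0,T]\to[0,1]$ with $|\dot\chi|\le3/T$ and $\chi(T)=0$, extended by zero. On $\R$, its derivative is a measure with an atom of mass $\chi(0)$ at $t=0$. We write $\|\cdot\|_2$ for the norm of $L^2(\mathrm dz)$ and $\|\cdot\|$ for that of $L^2(\mathrm dt\dd z)$. For a weight $\phi$ we define
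\begin{gather*}
\cD_\phi:=\|\phi\chi\dot Z\|^2,\qquad \cL_\phi:=\|\phi'\chi\,(u^\sharp,\xi)\|^2,\\
\cB_\phi:=\chi(0)^2\|\phi Z(0)\|_2^2+T^{\alpha-1}\sup_{[0,T]}\|\phi Z\|_2^2 .
\end{gather*}
These are the quantity to be estimated, the error due to the weight, and the contribution of the ends of the time interval. Constants never depend on $\phi$, $\chi$, $K$ or $T$ unless we say so.

Let $g_\lambda(s)=(2\pi\lambda^2)^{-1/2}e^{-s^2/2\lambda^2}$. Convolutions and the unitary Fourier transform $f\mapsto\hat f(\tau)$ act in time, at a fixed label. We set
\[
f_\lambda:=g_\lambda*(\chi f),\qquad [f]_\lambda^2:=\int_\R\frac{\|\phi\hat f(\tau)\|_2^2}{1+\lambda^2\tau^2}\dd\tau .
\]
Since $\int g_{2\lambda}(s)|e^{is\tau}-1|^2\dd s=2(1-e^{-2\lambda^2\tau^2})$, Plancherel's theorem gives
\begin{equation}\label{eq:osc}
\|\phi\,g_\lambda*f\|\lesssim[f]_\lambda,\qquad
[\dot f]_\lambda^2\approx\lambda^{-2}\int g_{2\lambda}(s)\,\|\phi\,(f(\cdot-s)-f)\|^2\dd s .
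\end{equation}
We also have
\begin{equation}\label{eq:b}
[\dot\chi Z]_\lambda^2\lesssim\fb(\lambda):=\frac{\chi(0)^2}{\lambda}\|\phi Z(0)\|_2^2+\min\Big(\frac1T,\frac1\lambda\Big)\sup_{[0,T]}\|\phi Z\|_2^2 .
\end{equation}
Indeed, the atom gives the first term, and the rest of $\phi\dot\chi Z$ can be estimated either by its $L^2_t$ norm or by $\lambda^{-1/2}$ times its $L^1_t$ norm. As $0<\alpha<1$,
\begin{equation}\label{eq:bint}
\fb(1)+\int_1^\infty\lambda^{\alpha-1}\fb(\lambda)\dd\lambda\lesssim\cB_\phi .
\end{equation}

\subsection{Symmetrised variables}
Let $\beta(r):=(\Ri(r)-\frac14+2m^2)^{1/2}$, so that $\beta\ge m$. We define
\begin{equation}\label{eq:VWF}
\begin{gathered}
V:=\Big(\frac{u-U(r)}\sigma-\frac{y-r}2,\ \beta\,(y-r)\Big),\qquad W:=\p_aV=\Big(\frac p\sigma-\frac q2,\ \beta q\Big),\\
F:=\Big(\frac{J-1}\sigma-\frac{\Omega-\sigma}{2n},\ \beta\,\frac{\Omega-\sigma}n\Big),\qquad
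\sC:=\begin{pmatrix}0&(\Ri-\frac14)/\beta\\-\beta&0\end{pmatrix}.
\end{gathered}
\end{equation}
By \eqref{eq:kin}, $\dot F=W$. For every $A\in\mathbb C^2$,
\begin{equation}\label{eq:C}
|\operatorname{Re}(\bar A\cdot\sC A)|=\frac{2m^2}\beta|\operatorname{Re}(\bar A_1A_2)|\le m|A|^2 .
\end{equation}

\begin{lemma}\label{lem:V}
There holds
\begin{equation}\label{eq:drV}
\p_rV=\Sigma W+\sigma\big(\sC-\tfrac12\big)F+Q+L(r)V+\frac{v_x}{\sigma J}\,e_1 .
\end{equation}
Here $L$ is a bounded matrix, and $Q=N(r,F)F$ for a matrix $N$ that is uniformly Lipschitz in $F$ near $F=0$ and vanishes there.
\end{lemma}

\begin{proof}
Write $V=S(r)(u-U(r),y-r)$ and put $L=S'S^{-1}$. We use \eqref{eq:twist} and
\[
J^{-1}\p_y(u-U(r))=\Big(\frac\Omega J-\sigma\Big)+\frac{v_x}J,\qquad J^{-1}\p_y(y-r)=\frac1J-1 .
\]
The quantities $\Omega/J-\sigma$ and $1/J-1$ are smooth functions of $F$, since $\Omega-\sigma=nF_2/\beta$ and $J-1=\sigma(F_1+F_2/2\beta)$. Their linear parts are $(\Omega-\sigma)-\sigma(J-1)$ and $-(J-1)$. Applying $S$ to these linear parts gives
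\[
\Big(\frac{\Omega-\sigma}\sigma-\frac{J-1}2,\ -\beta(J-1)\Big)=\sigma\Big(-\frac{F_1}2+\frac{\Ri-\frac14}\beta F_2,\ -\beta F_1-\frac{F_2}2\Big),
\]
which is $\sigma(\sC-\frac12)F$. The Taylor remainder is $Q$.
\end{proof}

\subsection{Low time frequencies}

\begin{proposition}\label{prop:mono}
There is $\lambda_0\ge1$ such that, for every interior weight $\phi$ and every $\lambda\ge\lambda_0$,
\[
\|\phi W_\lambda\|^2\lesssim\delta^2\cD_\phi+\lambda^{-2}\cL_\phi+\cB_\phi .
\]
\end{proposition}

\begin{proof}
We drop the index $\phi$ and write $\dot W_\lambda=\p_t(W_\lambda)$. Let
\[
E(\lambda):=\|\sigma^{\frac12}\phi W_\lambda\|^2,\qquad H(\lambda):=\lambda^2\|\sigma^{\frac12}\phi\dot W_\lambda\|^2 .
\]
Since $\widehat{W_\lambda}=e^{-\lambda^2\tau^2/2}\widehat{\chi W}$, we have $\lambda E'=-2H$.

We apply \eqref{eq:bracket} with $\psi=\phi^2$, taking for $f$ and $g$ corresponding components of $\p_tV_\lambda$ and $V_\lambda$, and integrate over $t\in\R$. The two halves of the bracket agree after an integration by parts in time. This gives
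\begin{equation}\label{eq:key}
\iint\phi^2\,\dot W_\lambda\cdot\p_rV_\lambda=-\iint\phi\phi'\,\dot W_\lambda\cdot V_\lambda .
\end{equation}
Since $\oint\dot W_\lambda\dd a=0$, we may replace $V_\lambda$ on the right by $(V^\sharp)_\lambda$. The right side is therefore $O(\lambda^{-1}H^{1/2}\cL^{1/2})$. On the left, $\p_rV_\lambda=(\p_rV)_\lambda$. We insert \eqref{eq:drV} and call the five resulting integrals $\cI_1,\dots,\cI_5$.

\bullpar{Estimate for $\cI_1$}
The identity $-sg_\lambda(s)=\lambda^2g_\lambda'(s)$ gives
\[
(\Sigma W)_\lambda=\Sigma W_\lambda+\sigma\lambda^2\dot W_\lambda+\mathcal N,\qquad \mathcal N(t)=\int k(t,t')\,\chi W(t')\dd t',
\]
where $k(t,t')=g_\lambda(t-t')\int_t^{t'}(\dot\Sigma-\sigma)$. By \eqref{eq:twist}, $|\p_{t'}k|\lesssim\delta\,g_{2\lambda}(t-t')$. If $G$ is a primitive in time of $\chi W$, then
\[
\mathcal N(t)=-\int\p_{t'}k(t,t')\,\big(G(t')-G(t)\big)\dd t' .
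\]
So $\|\phi\mathcal N\|\lesssim\delta\lambda[\chi W]_\lambda$ by Jensen's inequality and \eqref{eq:osc}. Also $\int\Sigma\,\dot W_\lambda\cdot W_\lambda\dd t=-\frac12\int\dot\Sigma\,|W_\lambda|^2\dd t$. Hence
\[
\cI_1=H-\tfrac12E+O\big(\delta E+\delta H^{\frac12}[\chi W]_\lambda\big).
\]

\bullpar{Estimate for $\cI_2$}
We integrate by parts in time and use $\p_tF_\lambda=W_\lambda+g_\lambda*(\dot\chi F)$. Since $|F|\lesssim|Z|$, it follows from \eqref{eq:C}, \eqref{eq:osc} and \eqref{eq:b} that
\[
\cI_2=-\iint\phi^2\sigma\,W_\lambda\cdot\big(\sC-\tfrac12\big)\p_tF_\lambda\ge\big(\tfrac12-m\big)E-C(E\fb)^{\frac12}.
\]

\bullpar{Estimate for $\cI_3$}
Integrating by parts again, $|\cI_3|\lesssim E^{1/2}[\p_t(\chi Q)]_\lambda$. We claim that, for all $t,t'\in\R$,
\[
|\chi Q(t)-\chi Q(t')|\lesssim\delta\,|\chi F(t)-\chi F(t')|+\delta\min\Big(1,\frac{|t-t'|}T\Big)\mathbf 1_{[0,T]}(t)\,|F(t)| .
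\]
If one of the times lies outside $[0,T]$, this follows from $|Q|\lesssim\delta|F|$. Otherwise, marking values at $t'$ with a star,
\[
\chi Q-\chi^*Q^*=N\,(\chi F-\chi^*F^*)+(N-N^*)\,\chi^*F^* .
\]
Here $|N|+|F^*|\lesssim\delta$ and $\chi^*|N-N^*|\lesssim\chi^*|F-F^*|\le|\chi F-\chi^*F^*|+|\chi-\chi^*||F|$, which proves the claim. By \eqref{eq:osc}, the last term in the claim contributes at most $C\min(T^{-1},T\lambda^{-2})\sup\|\phi Z\|_2^2\lesssim\fb$ to $[\p_t(\chi Q)]_\lambda^2$. Since $\p_t(\chi F)=\chi W+\dot\chi F$, we obtain
\[
|\cI_3|\lesssim E^{\frac12}\big(\delta[\chi W]_\lambda+\fb^{\frac12}\big).
\]

\bullpar{Estimate for $\cI_4$}
We may subtract from $V_\lambda$ its mean on each isopycnal. As $\p_aV_\lambda=W_\lambda$, the Poincar\'e inequality in the labels gives $|\cI_4|\lesssim\lambda^{-1}(HE)^{1/2}$.

\bullpar{Estimate for $\cI_5$}
By \eqref{eq:approx}, $v_x/J=\dot q+O(\delta|\dot Z|)$. Moreover $(\dot q)_\lambda=\p_t(q_\lambda)-g_\lambda*(\dot\chi q)$ and $q=W_2/\beta$. Thus
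\[
|\cI_5|\lesssim\lambda^{-1}H^{\frac12}\big(\lambda^{-1}H^{\frac12}+\fb^{\frac12}+\delta\cD^{\frac12}\big).
\]

\bullpar{End of proof}
The terms $\frac12E$ in $\cI_1$ and $\cI_2$ cancel. Let $\alpha':=m+\frac\alpha2$, so that $2m<\alpha'<\alpha$. For $\lambda_0$ large and $\delta$ small, Young's inequality turns \eqref{eq:key} into the monotonicity formula
\begin{equation}\label{eq:mono}
-\lambda E'=2H\le\alpha'E+C\Big(\delta^2[\chi W]_\lambda^2+\fb+\lambda^{-2}(\delta^2\cD+\cL)\Big),\qquad\lambda\ge\lambda_0 .
\end{equation}
Since $\|\phi\widehat{\chi W}(\tau)\|_2$ is bounded, $E(\lambda)=O(\lambda^{-1})$ as $\lambda\to\infty$, with a constant that depends on the solution. We multiply \eqref{eq:mono} by $\lambda^{\alpha-1}$ and integrate over $(\lambda_1,\infty)$, where $\lambda_1\ge\lambda_0$. Using $\alpha<1$ and \eqref{eq:bint}, we get
\begin{multline}\label{eq:mono2}
\lambda_1^\alpha E(\lambda_1)+(\alpha-\alpha')\int_{\lambda_1}^\infty\lambda^{\alpha-1}E\dd\lambda\\
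\lesssim\delta^2\int_{\lambda_1}^\infty\lambda^{\alpha-1}[\chi W]_\lambda^2\dd\lambda+\cB+\lambda_1^{\alpha-2}(\delta^2\cD+\cL).
\end{multline}
For every $\tau\ne0$,
\[
\int_{\lambda_1}^\infty\frac{\lambda^{\alpha-1}\dd\lambda}{1+\lambda^2\tau^2}\lesssim|\tau|^{-\alpha}\lesssim\int_{\lambda_1}^\infty\lambda^{\alpha-1}e^{-\lambda^2\tau^2}\dd\lambda+\lambda_1^\alpha,
\]
as one sees by treating $\lambda_1|\tau|\le1$ and $\lambda_1|\tau|>1$ separately. The first term on the right of \eqref{eq:mono2} is therefore at most $C\delta^2\int_{\lambda_1}^\infty\lambda^{\alpha-1}E\dd\lambda+C\delta^2\lambda_1^\alpha\cD$. We absorb the integral, which is finite, into the left side and divide by $\lambda_1^\alpha$.
\end{proof}

\section{The local damping estimate}\label{sec:local}

We now add the virial identity that controls the high time frequencies.

\begin{lemma}\label{lem:virial}
Let $\phi$ be an interior weight, or the weight $1$ in the channel. Then
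\begin{multline*}
\iint\phi^2\chi^2\Big(\big(p-\tfrac\sigma2q\big)^2+\dot q^2+\big(\tfrac{\sigma^2}4-n\big)q^2\Big)\\
\le C\big(\delta\cD_\phi+\cB_\phi\big)+C\cD_\phi^{\frac12}\big(\cB_\phi+\cL_\phi+\|\phi\chi\xi\|^2\big)^{\frac12}.
\end{multline*}
\end{lemma}

\begin{proof}
Since $v_y=-u_x$ and $v_x=\{v,y\}$,
\[
u_x^2+v_x^2+\big(\Omega-\tfrac\sigma2\big)v_x=\{v,u\}-\tfrac\sigma2\{v,y\}.
\]
Let $\Theta:=(\Omega-\frac\sigma2)/J=\frac\sigma2+O(|Z|)$. By \eqref{eq:kin},
\[
\big(\Omega-\tfrac\sigma2\big)v_x=\Theta(\dot q+qu_x)=\p_t\big((\Theta-\tfrac\sigma2)q\big)+\tfrac\sigma2\dot q-\dot\Theta q+\Theta qu_x .
\]
We multiply by $\phi^2$ and integrate in space. The term $\frac\sigma2\dot q=\frac\sigma2\p_av$ drops out, and \eqref{eq:bracket} gives
\begin{multline*}
\int\phi^2\big(u_x^2+v_x^2-\dot\Theta q+\Theta qu_x\big)\\
=-\frac{\mathrm d}{\mathrm dt}\int\phi^2\big(\Theta-\tfrac\sigma2\big)q-\int(\phi^2)'u^\sharp\dot q+\frac12\int(\phi^2\sigma)'\xi\,\dot q .
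\end{multline*}
We have $\dot\Theta=nq-\frac\sigma2p+O(\delta|\dot Z|)$. By \eqref{eq:approx}, the parenthesis on the left equals
\[
(p-\sigma q)^2+\dot q^2-nq^2+\tfrac\sigma2q(2p-\sigma q)=\big(p-\tfrac\sigma2q\big)^2+\dot q^2+\big(\tfrac{\sigma^2}4-n\big)q^2
\]
up to $O(\delta|\dot Z|^2)$. Now multiply by $\chi^2$ and integrate over $[0,T]$. After an integration by parts, the time derivative contributes at most
\[
C\chi(0)^2\|\phi Z(0)\|_2^2+CT^{-\frac12}\cD_\phi^{\frac12}\sup_{[0,T]}\|\phi Z\|_2 .
\]
The last two terms are bounded by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}\label{prop:local}
For every interior weight $\phi$,
\[
\cD_\phi\lesssim\cB_\phi+\cL_\phi\lesssim\cB_\phi+K^{-2}\|\phi'\chi\dot Z\|^2 .
\]
\end{proposition}

\begin{proof}
The second inequality is \eqref{eq:poinc}. Lemma \ref{lem:virial} and \eqref{eq:poinc} give
\[
\cD_\phi\le C_1\|\phi\chi q\|^2+C(\cB_\phi+\cL_\phi).
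\]
We split the time frequencies of $\chi q$ at $|\tau|=R\ge1$. For $|\tau|>R$ we use $i\tau\,\widehat{\chi q}=\widehat{\chi\dot q}+\widehat{\dot\chi q}$. Thus
\[
\|\phi\chi q\|^2\le e^{\lambda_0^2R^2}\|\phi q_{\lambda_0}\|^2+2R^{-2}\cD_\phi+C[\dot\chi q]_1^2 .
\]
Fix $R$ so that $2C_1R^{-2}\le\frac14$. The last term is $O(\cB_\phi)$ by \eqref{eq:b} and \eqref{eq:bint}. The first is $O(\delta^2\cD_\phi+\cL_\phi+\cB_\phi)$ by Proposition \ref{prop:mono}. For $\delta$ small, the multiples of $\cD_\phi$ can be absorbed.
\end{proof}

In the strip this is all that we need. Let $\phi_\eta:=e^{-\eta|r|}$. We apply Proposition \ref{prop:local} to $(\phi_\eta-\epsilon)_+$ and let $\epsilon\to0$. Since $\dot Z$ is bounded, $\cD_{\phi_\eta}$ is finite, and we obtain $\cD_{\phi_\eta}\lesssim\cB_{\phi_\eta}+\eta^2\cD_{\phi_\eta}$. Hence, under H0,
\begin{equation}\label{eq:strip}
\cD_{\phi_\eta}\lesssim\cB_{\phi_\eta}\qquad\text{uniformly for small }\eta>0 .
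\end{equation}

\section{The channel}\label{sec:channel}

In this section $I=[0,1]$, we assume H0 and H1, and $K=1$. We write $\cD,\cB$ for the quantities with weight $1$.

\begin{proposition}\label{prop:channel}
If $\chi(0)=0$, then $\cD\lesssim\cB$.
\end{proposition}

We first show that H1 persists for speeds slightly inside the range of $U$.

\begin{lemma}\label{lem:hardy}
There are $\ell>0$ and $\vartheta<1$ such that $4\Ri(y_c)\le\vartheta$ and $\Lambda(U(y_c))\le\vartheta$ for all $y_c\in[0,\ell]\cup[1-\ell,1]$.
\end{lemma}

\begin{proof}
We treat the lower wall. The constant in Hardy's inequality $\int_0^\infty|\zeta|^2\le4\int_0^\infty y^2|\zeta'|^2$ is sharp on $C_c^\infty(0,\infty)$. Test functions concentrating at $y=0$ thus give $4\Ri(0)\le\Lambda_*<1$.

Let $\zeta\in H^1_0$ and $y_c\to0$. On $(0,y_c)$, the inequality $\int|\zeta|^2\le4\int(y-y_c)^2|\zeta'|^2$ bounds the quotient in H1 by $4\Ri(0)+o(1)$. Next, the bound $\Lambda(U(0))\le\Lambda_*$ extends to $H^1$ functions that vanish only at $y=1$, as one sees by multiplying them by $\min(y/\epsilon,1)$. The affine map of $(y_c,1)$ onto $(0,1)$ changes the coefficients by factors $1+o(1)$. So the quotient on $(y_c,1)$ is at most $\Lambda_*+o(1)$.
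\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:channel}]
Fix an interior weight $0\le\phi\le1$ equal to $1$ on $[\frac\ell2,1-\frac\ell2]$.

\bullpar{Reduction to finitely many wavenumbers}
Where $\phi\neq1$, the coefficient $\frac{\sigma^2}4-n$ has a positive lower bound. Lemma \ref{lem:virial} with weight $1$, followed by Proposition \ref{prop:local}, gives
\[
\cD\lesssim\|\phi\chi q\|^2+\|\chi\xi\|^2+\cB\lesssim\|\chi(u^\sharp,\xi)\|^2+\cB .
\]
We pass to the coordinates $(t,x,r)$. In them, $\p_t$ and $\p_x$ are taken at fixed $r$, a prime is the $r$-derivative at fixed $x$, and $f_k(t,r)$ is the $k$-th Fourier coefficient in $x$. The modes $|k|>k_0$ contribute at most $Ck_0^{-2}\cD$ to the right side, which is absorbed for $k_0$ large. It therefore suffices to prove that, for each $k\neq0$ and all large $\lambda$,
\begin{equation}\label{eq:goal}
\|\chi V_k\|^2\lesssim(\lambda^{-1}+\lambda^3\delta^2)\,\cD+\lambda^2\cB ,
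\end{equation}
where from now on constants may depend on $k$. We can then choose $\lambda$ large and $\delta$ small.

\bullpar{The Taylor--Goldstein system}
Let $h:=Y'=1/J$. The circulation $\Gamma(r):=\langle u+v\,\p_xY\rangle$ is independent of time by Kelvin's formula. By Stokes' theorem, $\Gamma'=\langle h\Omega\rangle=\sigma+O(\delta)$. The difference $\mathring u:=u-\Gamma=u^\sharp-\langle v\,\p_xY\rangle$ satisfies $|\mathring u|\lesssim\delta$ and, by \eqref{eq:poinc}, $\|\chi\mathring u\|^2\lesssim\cD$. With $D:=\p_t+\Gamma\p_x$, the identities \eqref{eq:kin} give, in the sense of distributions,
\begin{gather*}
Dh+\p_xu=-\p_x\big((h-1)\mathring u\big),\qquad
D(h\Omega)+\sigma\p_xu-n\,\p_xY=-\p_x\big((h\Omega-\sigma)\mathring u\big).
\end{gather*}
In addition,
\[
h\Omega=u'-\p_xv+O(\delta|\dot Z|),\qquad v=DY+\mathring u\,\p_xY .
\]
For $c\in\R$ let $w:=\Gamma-c$ and
\[
(\zeta,\upsilon)(c,r):=\int\chi(t)\,(Y_k,u_k)(t,r)\,e^{ikct}\dd t .
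\]
Under this transform $D$ becomes $ikw$, up to terms containing $\dot\chi$. These terms have squared norm $O(\cB)$ because $\chi(0)=0$. The quadratic terms and $(\Gamma'-\sigma)\upsilon$ have squared norm $O(\delta^2\cD)$. Up to such errors, the transform of $h\Omega$ is $\upsilon'+k^2w\zeta$. We arrive at
\begin{equation}\label{eq:TG}
w\zeta'+\upsilon=f_1,\qquad (w\upsilon)'+(k^2w^2-n)\zeta=f_2+wf_3,\qquad\zeta|_{r=0,1}=0,
\end{equation}
where $f:=|f_1|+|f_2|+|f_3|+\delta|\upsilon|$ satisfies
\begin{equation}\label{eq:f}
\iint f^2\dd r\dd c\lesssim\delta^2\cD+\cB .
\end{equation}
The transform of $V$ is $A:=(\upsilon/\sigma-\zeta/2,\ \beta\zeta)$. We estimate it for each $c$.

\bullpar{Case $c\notin[\Gamma(\ell),\Gamma(1-\ell)]$}
Let $r_c$ be the point of $[0,1]$ where $|w|$ is smallest. Then $|w|\ge(1-C\delta)|U-U(r_c)|$, and Lemma \ref{lem:hardy} applies at $r_c$. Testing \eqref{eq:TG} against $\zeta$ gives
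\[
\int_0^1\Big(w^2(|\zeta'|^2+k^2|\zeta|^2)-n|\zeta|^2\Big)=\int_0^1\big(f_1w\bar\zeta'+(f_2+wf_3)\bar\zeta\big).
\]
For $\delta$ small, the left side controls the $L^2$ norms of $w\zeta'$, $w\zeta$ and $\zeta$, uniformly in $c$. Since $\upsilon=f_1-w\zeta'$, we obtain $\int_0^1|A|^2\lesssim\int_0^1f^2$.

\bullpar{Case $c=\Gamma(r_c)$ with $r_c\in[\ell,1-\ell]$}
Now $|w|\approx|r-r_c|$, and \eqref{eq:TG} reads
\[
wA'=\sigma\big(\sC-\tfrac12\big)A+O(|w||A|+f).
\]
Since $m<\frac12$, it follows from \eqref{eq:C} that
\[
\operatorname{sgn}(w)\,(|A|^2)'\lesssim|A|^2+w^{-2}f^2 .
\]
Let $\lambda\ge\max(\lambda_0,2/\ell)$. On each side of $r_c$ we apply Gr\"onwall's inequality outwards from a point $r_1$ with $\frac1{2\lambda}\le|r_1-r_c|\le\frac1\lambda$, and we average over $r_1$. This gives
\begin{equation}\label{eq:obs}
\int_0^1|A|^2\lesssim\lambda\int_{|r-r_c|\le1/\lambda}|A|^2+\lambda^2\int_0^1f^2
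\lesssim\lambda\int_0^1\phi^2e^{-\lambda^2k^2w^2}|A|^2+\lambda^2\int_0^1f^2 .
\end{equation}
By the previous case, the resulting bound for $\int_0^1|A|^2$ holds for every $c\in\R$.

\bullpar{End of proof}
The function $e^{-\lambda^2k^2w^2/2}A$ is the Fourier transform in time of
\[
\mathcal O(t,r):=\int g_\lambda(s)\,e^{-ik\Gamma s}\,(\chi V_k)(t-s,r)\dd s .
\]
Along an isopycnal, $\p_xV\dd x=W\dd a$. So, in Lagrangian labels,
\[
2\pi ik\,\mathcal O(t,r)=\oint\int g_\lambda(s)\,e^{-ik(X(t-s)+\Gamma s)}\,(\chi W)(t-s)\dd s\dd a .
\]
We extend $X$ by $\dot X=\Gamma$ outside $[0,T]$. Since $|\mathring u|\lesssim\delta$, we have $X(t-s)+\Gamma s=X(t)+O(\delta|s|)$. Therefore
\[
|\mathcal O|\lesssim\oint\big(|W_\lambda|+\delta\lambda\,g_{2\lambda}*|\chi W|\big)\dd a .
\]
By Proposition \ref{prop:mono} and $\cL_\phi\lesssim\cD$, we get $\|\phi\,\mathcal O\|^2\lesssim(\lambda^{-2}+\delta^2\lambda^2)\cD+\cB$. Integrating \eqref{eq:obs} in $c$, and using \eqref{eq:f} and Plancherel's theorem, we obtain \eqref{eq:goal}.
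\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We use the two cut-offs
\[
\chi_0:=\min\Big(1,\frac{3t}T,3-\frac{3t}T\Big),\qquad \chi_1:=\min\Big(1,2-\frac{2t}T\Big),\qquad 0\le t\le T .
\]

\subsection{Proof of Theorem \ref{thm:D}}
Take $\chi=\chi_0$. In the channel we use Proposition \ref{prop:channel}, and in the strip we let $\eta\to0$ in \eqref{eq:strip}. In both cases,
\begin{equation}\label{eq:damp}
\int_{T/3}^{2T/3}\|\dot Z\|_2^2\dd t\lesssim T^{\alpha-1}\sup_{[0,T]}\|Z\|_2^2 .
\end{equation}
The theorem follows from \eqref{eq:approx}. \qed

\subsection{Proof of Theorem \ref{thm:B}}
Fix any $\alpha\in(2\mu_*,1)$. We apply Proposition \ref{prop:channel}, or \eqref{eq:strip} with a fixed $\eta$, on the time interval $[-T/2,T/2]$ with the translate of $\chi_0$. The right side is $O(T^{\alpha-1})$, because $Z$ is bounded and the weight is square integrable. Letting $T\to\infty$ gives $\dot Z\equiv0$, that is, $\p_x\bv=0$ and $\p_xb=0$. Then $v=0$, since $\int_\T v\dd x=0$. Averaging \eqref{eq:B} in $x$ shows that $u$ and $b$ do not depend on time. \qed

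\subsection{Proof of Theorem \ref{thm:A}}
Take $\alpha=4\kappa$.

\bullpar{Growth}
We may assume that $M:=\sup_{[0,T]}d_2$ is finite. By Lemma \ref{lem:P}, the pseudomomentum is conserved on $[0,T]$. In the channel this is the case $\psi=1$, and in the strip we use $\psi_0(r/R)$ for a bump function $\psi_0$ and let $R\to\infty$. The same lemma gives $|P|\lesssim M\|q(t)\|_2\lesssim M\|\dot Z(t)\|_2$ for every $t$. By \eqref{eq:damp},
\[
TP^2\lesssim M^4T^{\alpha-1},
\]
which is \eqref{eq:growth}.

\bullpar{Exit}
Suppose that $d_\infty\le\delta_0$ for all $t\geq0$. In the channel $d_2\lesssim\delta_0$, so \eqref{eq:growth} forces $P=0$. In the strip, we use \eqref{eq:strip} with $\chi=\chi_1$ and let $T\to\infty$ for fixed $\eta$. This gives
\[
\int_0^\infty\|\phi_\eta\dot Z\|_2^2\dd t\lesssim\|Z(0)\|_2^2 .
\]
Lemma \ref{lem:P} extends by approximation to $\psi=\phi_\eta^2$. Its first bound shows that $P_\psi(t_j)\to0$ along some sequence $t_j\to\infty$. Its second bound, with $|\psi'|\le2\eta\psi$, then gives $|P_\psi(0)|\lesssim\eta\|Z(0)\|_2^2$. Letting $\eta\to0$, we get $P=0$.

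\bullpar{Genericity}
If data converge in $W^{1,\infty}\cap H^1$, the integrands in \eqref{eq:P} converge locally uniformly. Their tails are uniformly small by the first bound in Lemma \ref{lem:P}. So $P$ is continuous, and $P\ne0$ is an open condition.

Given any datum, a small $C^\infty_c$ change of $b$ makes $\xi\not\equiv0$. Since $\xi$ lies in $L^2$ and vanishes on the walls, it is not harmonic. Hence $\int\xi\,\Delta\Psi\ne0$ for some $\Psi\in C_c^\infty$ supported in the interior. Adding $s(\Psi_y,-\Psi_x)$ to the velocity changes $P$ by $s\int\xi\,\Delta\Psi$, so $P\ne0$ for some arbitrarily small $s$. \qed

\subsection{Proof of Theorem \ref{thm:C}}
After reflecting $x$ if necessary, we may assume that $U'(y_*)>0$. Choose $\alpha\in(2\mu(y_*),1)$ with $2/(1-\alpha)<\gamma$. Choose $I'$ so small that $U',B'>0$ and $2\mu<\alpha$ on it, and an interval $I''$ around $y_*$ in its interior. We work in the local setting of Section \ref{sec:calc}. This fixes $\delta_0$, independently of $s$.

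\bullpar{The data}
Take $\nu>0$ so small that $\gamma(1-s\nu)>2/(1-\alpha)$. For small $\ep>0$, put
\[
K:=\lceil\ep^{-\nu}\rceil,\qquad T:=\ep^{-\frac2{1-\alpha}},\qquad\epsilon:=\ep^{1-s\nu},
\]
so that $T\le\epsilon^{-\gamma}$. Fix a nonzero $\varphi\in C_c^\infty$ supported in the interior of $I''$, and let
\[
b_0:=B\big(y-\ep K^{-1}\varphi(y)\cos Kx\big),\qquad \bv_0:=\bar\bv+(\Psi_y,-\Psi_x),\qquad\Psi:=-\ep K^{-2}\varphi(y)\cos Kx .
\]
The perturbation has $C^s$ norm $O(\ep K^{s-1})$, which is at most $\epsilon$ for small $\ep$. At $t=0$ we have $|Z|\lesssim\ep$ and
\[
\Omega-\sigma J=\ep\varphi\cos Kx+O(\ep K^{-1}),\qquad\xi=\ep K^{-1}\varphi\cos Kx+O(\ep^2K^{-2}).
\]
Fix an integer $j$ with $j\nu\ge1+1/(1-\alpha)$, so that $K^{-2j}T\le\ep^2$. Choose interior weights $0\le\phi_0,\dots,\phi_{j+1}\le1$, each equal to $1$ on the support of the preceding one, with $\phi_0=1$ near the support of $\varphi$. Constants may now depend on these weights. As $\ep\to0$,
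\begin{equation}\label{eq:P0}
P_{\phi_0}(0)=\pi\ep^2K^{-1}\big(\|\varphi\|_{L^2}^2+o(1)\big).
\end{equation}

\bullpar{The contradiction}
Suppose that the smooth solution exists and stays $\delta_0$-close in $\T\times I'$ up to time $T$. By uniqueness, it is $2\pi/K$-periodic in $x$. Take $\chi=\chi_1$. Then $\cB_{\phi_i}\lesssim\ep^2+T^{\alpha-1}\lesssim\ep^2$, and Proposition \ref{prop:local} gives $\cD_{\phi_i}\lesssim\ep^2+K^{-2}\cD_{\phi_{i+1}}$. Iterating, and using $\cD_{\phi_{j+1}}\lesssim T$, we find
\[
\int_0^{T/2}\|\phi_1\dot Z\|_2^2\dd t\lesssim\ep^2+K^{-2j}T\lesssim\ep^2 .
\]
So at some time $t_1\le T/2$ we have $\|\phi_1q(t_1)\|_2\lesssim\ep T^{-1/2}=o(\ep^2)$. By Lemma \ref{lem:P},
\[
|P_{\phi_0}(0)|\le|P_{\phi_0}(t_1)|+CK^{-2}\ep^2=o(\ep^2K^{-1}).
\]
This contradicts \eqref{eq:P0} for small $\ep$. \qed

\subsection{Proof of Theorem \ref{thm:E}}
Assume that $\Lambda(U(0))>1$; the other wall is treated in the same way. On $(-\infty,U(0))$ the function $\Lambda$ is continuous. It tends to $0$ at $-\infty$, and it exceeds $1$ near $U(0)$, as a fixed test function shows. Hence $\Lambda(c_*)=1$ for some $c_*<U(0)$. The supremum is attained at a simple Sturm--Liouville eigenfunction $\zeta_*$.

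For $c$ near $c_*$, let $w=U(r)-c>0$. Given a small function $\zeta(x,r)$ that vanishes at $r=0,1$, we define a flow in the frame moving with speed $c$ by
\[
Y=r+\zeta,\qquad u=c+\frac{w}{Y_r},\qquad v=\frac{w\,Y_x}{Y_r},\qquad b=B(r).
\]
It is incompressible, and its material derivative is $w\,\p_a$. The buoyancy is thus transported, and the vorticity equation $\dot\Omega=nq$ is equivalent to
\[
\mathcal F(c,\zeta):=-\big(w\,\Omega-n\,\zeta\big)^\sharp=0 .
\]
The pressure is then periodic in $x$, since $\p_x\Pi=-(u-c)u_x$ on the lower wall.

We regard $\mathcal F(c,\cdot)$ as a smooth map from $C^{2,1/2}$ functions with zero boundary values to $C^{0,1/2}$ functions, all even and of zero mean in $x$. Then $\mathcal F(c,0)=0$ and
\[
\p_\zeta\mathcal F(c,0)\,\zeta=\nabla\cdot(w^2\nabla\zeta)+n\,\zeta .
\]
This is a symmetric Fredholm operator of index zero. At $c=c_*$, its kernel is spanned by $\zeta_*\cos x$, because $\Lambda(c_*)=1$ excludes higher wavenumbers. The $c$-derivative of its quadratic form on the kernel is $2\int w\,|\nabla(\zeta_*\cos x)|^2\ne0$. These are the hypotheses of the Crandall--Rabinowitz theorem on bifurcation from a simple eigenvalue \cite[Theorem 1.7]{CR}. It provides solutions $\zeta=s\,\zeta_*\cos x+o(s)$ in $C^{2,1/2}$, with $c\to c_*$ as $s\to0$. These are the required waves. \qed

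\end{document}
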